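\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\title[Dynamics of Quantum Gases with Singular Interactions]{Existence of the Equilibrium Dynamics \\ for Infinite Quantum Gases with \\ Hard Cores and Singular Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Def]{Example}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ren}{\mathcal{R}}
\newcommand{\Hil}{\mathcal{H}}
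\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{abstract}
We study a Bose or Fermi gas in~$\R^d$ with a superstable, rapidly decaying pair potential, which may have a hard core, a power singularity and arbitrary discontinuities. For every thermodynamic limit of Gibbs states, at any positive temperature and any chemical potential, the time evolution is constructed as an automorphism group of the von Neumann algebra generated by the local observables. It satisfies the KMS condition and has an almost linear light cone. The result covers the quantum gas of hard spheres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let~$V : \R^d \rightarrow (-\infty, \infty]$, $d \geq 1$, be an even measurable function, the pair potential of a gas of identical particles. Four conditions are imposed on it:
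\begin{itemize}
\item[(i)] $V$ is bounded below, and~$V(x)=\infty$ for~$|x| \leq r_0$, where~$r_0 \geq 0$.
\item[(ii)] $V$ has at most a \emph{power singularity}: for some~$p \geq 1$, one has~$|V(x)| \leq C\,(|x|-r_0)^{-p}$ if~$r_0 < |x| \leq r_0+1$.
\item[(iii)] $V$ \emph{decays rapidly}: for every~$l$, one has~$|V(x)| \leq C_l\, |x|^{-l}$ if~$|x| > r_0+1$.
\item[(iv)] $V$ is \emph{superstable}: there are~$c_1, c_2>0$ such that
\[ \sum_{i<j} V(x_i-x_j) \geq \sum_{z \in \Z^d} \big( c_1\, n_z^2 - c_2\, n_z \big) \]
for all finite configurations, $n_z$ being the number of points in~$z+[0,1)^d$.
\end{itemize}
No continuity is required, and the case~$r_0=0$ without a hard core is allowed.

\begin{Example} \textbf{(Hard spheres and other standard potentials)}
If~$r_0>0$, then~(iv) follows from~(i) and~(iii). Thus hard spheres and square wells are included. Condition~(iv) also holds if~$V \geq 0$ and~$V$ is bounded away from zero near the origin, as for soft spheres and the Yukawa potential~$e^{-|x|}/|x|$. Another example in~$d \leq 3$ is the Lennard-Jones potential~$|x|^{-12} - |x|^{-6}$, cut off at a finite distance (see~\cite{ruelle70}). \hfill $\Diamond$
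\end{Example}

Let~$\F$ be the bosonic or fermionic Fock space over~$L^2(\R^d)$. A configuration is \emph{admissible} if all its distances exceed~$r_0$, and~$P$ denotes multiplication by the indicator function of the admissible configurations. A \emph{container} is a bounded open set~$D \subset \R^d$. We let~$\F(D) \subset \F$ be the Fock space over~$L^2(D)$. The Hamiltonian
\[ H = \sum_i (-\Delta_i - \mu) + \sum_{i<j} V(x_i-x_j) \:, \qquad \mu \in \R \:, \]
is the self-adjoint operator on~$P\F(D)$ whose form domain in the $N$-particle sector consists of the wave functions in~$H^1_0(D^N)$ of finite potential energy. For~$\beta>0$, the Gibbs state and the time evolution are given by
\[ \rho = \rho_D = Z^{-1} e^{-\beta H} \:, \qquad \omega_D(A) = \Tr (\rho A) \:, \qquad \tau^D_t(A) = e^{itH} A\, e^{-itH} \:. \]
The partition function~$Z$ is finite by~(iv). Schatten norms are written as~$\|\cdot\|_q$, so that~$\|A \rho^{1/2}\|_2^2 = \omega_D(A^*A)$.

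For an open cube~$\Lambda$, let~$\B(\Lambda)$ be the von Neumann algebra generated by the fields in~$\Lambda$. It is isomorphic to the algebra of all bounded operators on~$\F(\Lambda)$. The \emph{local observables} are those local operators which respect the hard core,
\[ \A(\Lambda) = \big\{ A \in \B(\Lambda) \:\big|\: [A,P]=0 \big\} \:, \qquad \A = \bigcup_R \A(\Lambda_R) \:, \qquad \Lambda_R = (-R,R)^d \:. \]
A sequence of containers is \emph{exhausting} if each~$\Lambda_R$ lies in all but finitely many of them.

The problem is to define the time evolution of the infinite gas. If the Green's functions on the left of~\eqref{green} below have limits, these determine a unitary group on some Hilbert space~\cite[Section~6.3.4]{BR}. This space could be larger than the one generated by the local observables at time zero, in which case the present would not determine the future. The problem of excluding this possibility goes back to the work on Green's functions in the 1970s and 1980s; see~\cite{DLL, siebert} for recent discussions. We solve it for all the above potentials.

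\begin{Thm} \label{thmmain}
Assume~{\rm{(i)--(iv)}}. Then the following holds for bosons and for fermions, for all~$\beta>0$ and~$\mu \in \R$.
\begin{itemize}[leftmargin=2em]
\item[{\rm{(a)}}] For~$A \in \A$, $\varepsilon \in (0,1)$ and large~$R$ there are observables~$A_R(t) \in \A(\Lambda_R)$, independent of~$D$ and~$\beta$, such that~$\|A_R(t)\| \leq \|A\|$ and
\beq \label{cone}
\lim_{R \rightarrow \infty} \; \sup_{D \supset \Lambda_R} \; \sup_{|t| \leq R^{1-\varepsilon}} \big\| \big( \tau^D_t(A) - A_R(t) \big) \rho_D^{1/2} \big\|_2 = 0 \:.
\eeq
\item[{\rm{(b)}}] Every exhausting sequence has a subsequence~$(D_\nu)$ along which the Gibbs states converge on~$\A$. For any such subsequence, let~$(\Hil, \pi, \Omega)$ be the GNS representation of the limit state~$\omega$, and let~$\M = \pi(\A)''$. Then there is a self-adjoint operator~$L$ on~$\Hil$ with~$L\Omega=0$ such that~$\tau_t = e^{itL} \cdot e^{-itL}$ maps~$\M$ onto itself and
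\beq \label{green}
\lim_{\nu \rightarrow \infty} \omega_{D_\nu} \big( \tau^{D_\nu}_{t_1}(A_1) \cdots \tau^{D_\nu}_{t_k}(A_k) \big)
= \big\la \Omega, \tau_{t_1}(\pi(A_1)) \cdots \tau_{t_k}(\pi(A_k))\, \Omega \big\ra
\eeq
for all~$A_j \in \A$ and~$t_j \in \R$. The vector~$\Omega$ defines a $\beta$-KMS state of~$(\M, \tau)$.
\end{itemize}
\end{Thm} \noindent
It follows that~$e^{-\beta L}$ is the modular operator of~$(\M, \Omega)$, so that~$L$ is determined by~$\omega$. The theorem does not cover tails with a fixed power decay, or states which are not normal with respect to an equilibrium state.

The closest earlier results, as far as we know them, concern the following situations:
\begin{itemize}[leftmargin=2em]
\item[(1)] For classical particles, the equilibrium dynamics was constructed by Lanford~\cite{lanford} and, for hard spheres, by Alexander~\cite{alexander}.
\item[(2)] For quantum gases, limits of Green's functions were obtained by Ruelle~\cite{ruelle71} at low density and by Park~\cite{park84, park85} for superstable interactions. They lead to the enlarged Hilbert space mentioned above.
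\item[(3)] If the interaction has an ultraviolet cutoff, the dynamics of fermions exists on the CAR algebra~\cite{NT, GNRS, HLS}. For bounded continuous potentials without cutoff, it acts on the larger algebras of Buchholz~\cite{buchholz} and Siebert~\cite{siebert}. The KMS property of limit states is left open in~\cite{siebert}.
\item[(4)] For lattice bosons, Deuchert, Lampart and Lemm~\cite{DLL} proved an analog of Theorem~\ref{thmmain}. Following~\cite{KVS}, they replace the Hamiltonian by a sum of bounded local terms and use Lieb-Robinson bounds. Our last step is of the same kind.
\item[(5)] In the continuum without cutoff, Lemm, Lu and Singh~\cite{LLS} recently proved a Lieb-Robinson bound for fermions in one dimension with a smooth, bounded potential of finite range. Their states need not be in equilibrium.
\end{itemize}
For our potentials, cutting off particle numbers and momenta does not approximate~$H$. A wave function of hard spheres typically has a kink where two spheres touch. The Laplacian of its extension by zero then contains a surface measure, and a momentum cutoff turns this measure into a function whose $L^2$-norm diverges with the cutoff. What we need instead is an error which decays like a high power of the cutoff.

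Our approach has a parallel in the work of Finster and R\"oken~\cite{FR} on a Dirac Hamiltonian to which elliptic theory does not apply globally. They isolate the boundary in an auxiliary self-adjoint problem, treat this problem by spectral theory, and join it to the rest using finite propagation speed. In our setting the boundary is the contact set in configuration space, and the auxiliary problems are those of at most~$n$ particles. Their functional calculus yields bounded $k$-body interactions of finite propagation which reproduce~$H$ at low energies (Section~\ref{secfew}). No regularity of wave functions enters. Using estimates for the Gibbs state (Section~\ref{secgibbs}), we then show that these pieces fit together in the gas, because in a short time it is unlikely that more than~$n$ particles become linked by interactions (Section~\ref{seceff}). The resulting Hamiltonian has a finite Lieb-Robinson velocity, which gives the theorem (Section~\ref{secproof}).

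Replacing a hard core by effective few-body interactions is an old idea in physics~\cite{HY, NVB}. Cluster expansions for Brownian paths go back to Ginibre~\cite{ginibre}, and the interpolation which we use is that of Brydges and Federbush~\cite{BF}.

\section{Estimates for the Gibbs State} \label{secgibbs}
Unless stated otherwise, constants are independent of the container. We write~$S(\sigma)$ for the entropy of a state and~$S(\sigma|\rho) = \beta \Tr(\sigma H) - S(\sigma) + \log Z \geq 0$ for the relative entropy. Standard properties of entropies and Schatten norms are used freely (see~\cite{OP, tr}). We let~$N(\Lambda)$ be the number of particles in~$\Lambda$ and set
\[ \theta_y(x) = \big(1+\kappa^2 |x-y|^2 \big)^{-d-1} \:, \qquad N_y = \dG(\theta_y) \:, \]
where~$\kappa \in (0,1]$ is fixed in the next proof.

We begin with geometric localization (see~\cite{lewin}). For~$0 < \epsilon \leq 1/2$, let~$\varphi_1^2 = \epsilon \theta_y$ and~$\varphi_2^2 = 1-\epsilon \theta_y$ with~$\varphi_i>0$. Second quantization of~$f \mapsto \varphi_1 f \oplus \varphi_2 f$ gives an isometry~$\mathcal{J} : \F \rightarrow \F \otimes \F$. We denote the marginals of~$\mathcal{J} \sigma \mathcal{J}^*$ by~$\sigma_1$ and~$\sigma_2$. The reduced density matrices of~$\sigma_i$ arise from those of~$\sigma$ by multiplying by~$\varphi_i$ in every variable.

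\begin{Lemma} \label{lemmaentropy}
If~$\sigma$ has finite energy and commutes with the particle number, then
\[ S(\sigma|\rho) \geq S(\sigma_2|\rho) + c_\epsilon \Tr \Big( \sigma \big( \dG(-\varphi_1 \Delta \varphi_1) + N_y^2 \big) \Big) - C_\epsilon \:, \]
where~$c_\epsilon, C_\epsilon>0$ are independent of~$y$.
\end{Lemma}
\begin{proof}
Set~$h = 1-\varphi_2^4$, so that~$\epsilon \theta_y \leq h \leq 2 \epsilon \theta_y$. The number~$c_{ij} = 1-\varphi_2(x_i)^2 \varphi_2(x_j)^2$ lies between~$h_i = h(x_i)$ and~$h_j$. With~$V_{ij} = V(x_i-x_j)$ it follows that
\[ \sum_{i<j} c_{ij} V_{ij} \geq \sum_{i<j} \min(h_i, h_j)\, V_{ij} - \sum_{i<j} |h_i-h_j|\, (V_{ij})_- \:. \]
We apply~(iv) to the points with~$h_i>u$ and integrate over~$u>0$. This bounds the first sum from below by~$\epsilon \sum_z \theta_y(z) (c\, n_z^2 - C n_z)$, uniformly in~$\kappa$. Next,
\[ |h(x)-h(x')| \leq C \kappa \epsilon\, (1+|x-x'|)^C \sqrt{\theta_y(x)\, \theta_y(x')} \:. \]
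By~(i) and~(iii), the second sum is therefore at most~$C \kappa \epsilon \sum_z \theta_y(z)\, n_z^2$. We fix~$\kappa$ so small that it can be absorbed. The IMS formula and the bound~$|\nabla \varphi_1|^2 + |\nabla \varphi_2|^2 \leq C \epsilon \theta_y$ now give
\[ \Tr(\sigma H) - \Tr(\sigma_2 H) \geq \Tr \Big( \sigma \Big( \dG(-\varphi_1 \Delta \varphi_1) + \epsilon \sum\nolimits_z \theta_y(z) (c\, n_z^2 - C n_z) \Big) \Big) \:. \]
Let~$k = -\frac{\beta}{2} \Delta + 1 + |x-y|$ on~$L^2(\R^d)$. Subadditivity and the Gibbs variational principle for~$\dG(k)$ yield
\[ S(\sigma) - S(\sigma_2) \leq S(\sigma_1) \leq \Tr \big( \sigma\, \dG(\varphi_1 k \varphi_1) \big) + C \:. \]
We subtract this from~$\beta$ times the preceding inequality. The terms linear in~$n_z$ are absorbed, up to a constant, because~$\sum_z \theta_y(z) (1+|z-y|)^2 \leq C$. Finally, $N_y^2 \leq C \sum_z \theta_y(z)\, n_z^2$.
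\end{proof}

Exponential bounds of the following type were first obtained by Park~\cite{park84, park85}. We give a proof under our assumptions.
\begin{Prp} \label{prpmoments}
For every~$\lambda>0$, one has~$\omega_D(e^{\lambda N_y}) \leq C_\lambda$ uniformly in~$y$. For every cube~$\Lambda$, the restrictions of the states~$\omega_D$ to~$\B(\Lambda)$ are relatively compact in trace norm.
\end{Prp}
\begin{proof}
Let~$F$ be a real symmetric function of the configuration which is Lipschitz in each sector, with~$F$ and~$\nabla F$ growing at most exponentially in~$N$. Set~$w = \omega_D(F^2)$. The states~$\sigma = F \rho F/w$ and~$\sigma' = \rho^{1/2} F^2 \rho^{1/2}/w$ have the same non-zero eigenvalues. If~$H\psi = E \psi$, the energy of~$F\psi$ equals~$E\, \|F \psi\|^2 + \| (\nabla F) \psi\|^2$. Hence
\beq \label{ims}
w\, S(\sigma|\rho) = w\, S(\sigma'|\rho) + \beta\, \omega_D \big( |\nabla F|^2 \big) \:,
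\eeq
all energies being finite by~(iv).

We choose~$F = e^{\lambda N_y}$, so that~$|\nabla F|^2 \leq C N_y F^2$. Let~$\chi_j$ be the indicator function of~$j-1 \leq N_y < j$ and~$w_j = \omega_D(\chi_j F^2)$. Then~$\sigma'$ is a convex combination, with weights~$w_j/w$, of states bounded by~$e^{2 \lambda j} \rho/w_j$. Convexity and operator monotonicity of the logarithm imply
\[ w\, S(\sigma'|\rho) \leq \sum_{j \geq 1} w_j \log \big( e^{2 \lambda j}/w_j \big) \leq \sum_{j \geq 1} \big( (2 \lambda+1)\, j\, w_j + e^{-j} \big) \:. \]
With Lemma~\ref{lemmaentropy} we obtain~$\omega_D(N_y^2 F^2) \leq C\, \omega_D((1+N_y) F^2) + C$. Treating large and bounded values of~$N_y$ separately gives~$\omega_D(F^2) \leq C$.

For~$\sigma=\rho$, Lemma~\ref{lemmaentropy} bounds the expectation of~$\dG(1-\Delta_\Lambda)$, where~$\Delta_\Lambda$ is the Neumann Laplacian. This operator has compact resolvent on~$\F(\Lambda)$, which gives the second claim.
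\end{proof}

All heat semigroups are extended by zero to the inadmissible configurations. The Feynman-Kac formula then reads
\beq \label{FK}
(e^{-sH} \psi)(x) = \E_x \Big[ \prod_{e} e^{-\int_0^s V(q_e(u))\, du} \; \psi(q(s)) \Big] \:.
\eeq
Here the~$q_i$ are independent Brownian paths with generator~$\Delta$ starting at~$x_i$, and~$q_e = q_i-q_j$ for a pair~$e=\{i,j\}$. Killing outside~$D$ and a factor~$e^{\mu s}$ per particle are included in~$\E_x$. The formula follows from the one for~$\min(V,M)$ by monotone convergence of forms~\cite{forms}. For a time-dependent potential~$v$, let~$\T_v(s)$ be the operator on~$\F(D)$ obtained by inserting~$\prod_j \exp(-\int_0^s v(u, q_j(u))\, du)$ into~\eqref{FK}.

We define~$a_k$, mapping into~$L^2(D^k) \otimes \F(D)$, on the $N$-particle sector by
\[ (a_k \psi)(x) = a_k(x) \psi = \sqrt{N!/(N-k)!}\; \psi(x, \cdot) \:, \qquad x \in D^k \:. \]

\begin{Lemma} \label{lemmaschatten}
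Suppose that~$v(u, \cdot) \geq -\lambda \sum_{i=1}^k \theta_{y_i(u)}$ with continuous paths~$y_i$. Then
\beq \label{Tv}
\| \T_v(s) \|_{\beta/s} \leq C_{k, \lambda}\, Z^{s/\beta} \qquad \text{for~$0<s \leq \beta$} \:.
\eeq
Moreover, for almost all~$x \in D^k$,
\beq \label{ak}
\| a_k(x)\, \rho^{1/4} \|_4 \leq C_k \:.
\eeq
\end{Lemma}
\begin{proof}
By monotone convergence and lower semicontinuity of Schatten norms, we may assume that~$v$ is bounded. We may also replace~$v$ by its time averages~$v_j$ over dyadic intervals of length~$u$. Indeed, these converge to~$v$ boundedly almost everywhere, so that the operators converge strongly in each sector. Now~$\T_v(s)$ is a product of factors~$e^{-u(H+\dG(v_j))}$. The Golden-Thompson and Jensen inequalities give
\[ \Tr e^{-\beta(H+\dG(v_j))} \leq Z\, \sup\nolimits_y \omega_D \big( e^{\beta \lambda k N_y} \big) \leq C Z \:, \]
and~\eqref{Tv} follows from H\"older's inequality.

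Next let~$s=\beta/8$. Conditioning on the first~$k$ paths in~\eqref{FK}, we can write~$a_k(x)\, e^{-sH} = \mathcal{K} a_k$ with~$\mathcal{K} \Psi = \int \mathcal{K}(y) \Psi(y)\, dy$. By~\eqref{Tv}, the norm~$\|\mathcal{K}(y)\|_8$ is bounded by~$C Z^{1/8}$ times the free heat kernel at~$x-y$. Setting~$g(y) = \prod_i \theta_{x_i}(y_i)$, we get
\begin{align*}
\| \mathcal{K} g^{-1/2} \|_8^2 &= \Big\| \int \mathcal{K}(y)\, \mathcal{K}(y)^*\, \frac{dy}{g(y)} \Big\|_4 \leq C Z^{1/4} \:, \\
\| g^{1/2} a_k \rho^{1/8} \|_8^2 &\leq \Big\| \rho^{1/8} \prod\nolimits_i N_{x_i}\; \rho^{1/8} \Big\|_4 \leq \omega_D \Big( \prod\nolimits_i N_{x_i}^4 \Big)^{1/4} \leq C \:.
\end{align*}
The second line uses the Lieb-Thirring inequality~$\Tr (Y^{1/2} X Y^{1/2})^4 \leq \Tr (X^4 Y^4)$ for~$X, Y \geq 0$. H\"older's inequality gives~\eqref{ak}.
\end{proof}

A family of Hilbert-Schmidt operators~$\zeta = \zeta_D$ on~$P\F(D)$ is called \emph{dominated} if
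\[ \sup \big\{ \|X \zeta\|_2 \:\big|\: \|X\| \leq 1,\; \|X \rho^{1/2}\|_2 \leq \delta \big\} \longrightarrow 0 \qquad \text{as~$\delta \rightarrow 0$, uniformly in~$D$} \:. \]

\begin{Prp} \label{prpdom}
For~$A \in \A(\Lambda)$, the family~$(A \rho_D^{1/2})_{D \supset \Lambda}$ is dominated.
\end{Prp}
\begin{proof}
The dominated families form a vector space which is closed under uniform limits. Call a bounded operator~$B$ \emph{good} if it preserves~$P\F(D)$ and~$B \rho^{1/2}$ is dominated. Replacing~$X$ by~$XB$, one sees that good operators preserve domination. Monotonicity of the relative entropy under the measurement~$\{X^*X, 1-X^*X\}$ gives
\[ \Tr (\sigma X^*X)\, \log \delta^{-2} \leq S(\sigma|\rho) + \log 2 \:. \]
Thus~$\zeta$ is dominated if~$\zeta \zeta^* \leq w \sigma$ for a state~$\sigma$, with~$w$ and~$w S(\sigma|\rho)$ uniformly bounded. Let~$\mathcal{Z}$ be the class of dominated families with~$\sup_D \|(1+N_0)^l \zeta\|_2 < \infty$ for all~$l$. It contains~$\rho^{1/2}$. We claim that~$a(f)$ and~$Pa^*(f)$ preserve~$\mathcal{Z}$ for all~$f \in C^\infty_0(\Lambda)$. The moment bounds are preserved by the usual number estimates, so only domination is in question.

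We take~$\sigma=\rho$ and~$y=0$ in Lemma~\ref{lemmaentropy} to get~$S(\sigma_2|\rho) \leq C_\epsilon$. Up to a constant and a sign in each sector, $B=\Gamma(\varphi_2)\, a(f)$ is the partial inner product of~$\mathcal{J}$ with the one-particle vector~$f/\varphi_1$ in the first factor. Hence~$B$ is bounded and~$B \rho B^* \leq C \sigma_2$, so that~$B$ is good. Since~$0 \leq 1-\Gamma(\varphi_2) \leq \epsilon N_0$, the limit~$\epsilon \rightarrow 0$ proves the claim for~$a(f)$.

Using a non-negative smooth partition of unity, we write~$f = \sum_j f_j$ with~$f_j$ supported within a small distance~$\epsilon$ of a point~$y_j$. Let~$0 \leq g_j \leq 1$ be smooth, equal to zero for~$|x-y_j| \leq r_0+2\epsilon$ and to one for~$|x-y_j| \geq r_0+3\epsilon$. On the range of~$\Gamma(g_j)$, the operator~$a^*(f_j)/\|f_j\|$ is isometric. By~(ii) and~(iii), it raises the energy form by at most~$C (1+N_0)$, with~$C$ depending on~$f_j$ and~$\epsilon$. For~$F=\Gamma(g_j)$, the right side of~\eqref{ims} is bounded because~$\sigma' \leq \rho/w$. Together, this shows that~$a^*(f_j)\, \Gamma(g_j)$ is good. On admissible states, $Pa^*(f) - \sum_j a^*(f_j)\, \Gamma(g_j)$ creates a particle with amplitude at most~$|f|$, and only at a distance between~$r_0$ and~$r_0+4\epsilon$ from another particle. By the Schwarz inequality, its norm on~$\zeta$ is at most~$C \sqrt{\epsilon}\, \|(1+N_0) \zeta\|_2$ with~$C$ independent of~$\epsilon$. This proves the claim for~$Pa^*(f)$.

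Since~$Pa^*(f) = Pa^*(f)P$, normal ordering shows that~$PB\rho^{1/2}$ is dominated for every polynomial~$B$ in these fields. For bosons the same holds for Weyl operators, whose power series converge on~$\rho^{1/2}$ uniformly by Proposition~\ref{prpmoments}. So it holds for all~$B$ in a strongly dense $*$-subalgebra of~$\B(\Lambda)$. By Kaplansky's theorem and the compactness in Proposition~\ref{prpmoments}, $A \rho^{1/2} = PA\rho^{1/2}$ is a uniform limit of such families.
\end{proof}

\section{Auxiliary Few-Body Problems} \label{secfew}
Let~$\alpha = 1/(4p+4)$. We fix an integer~$n$ so large that
\beq \label{bdef}
b := \frac{\alpha n}{4} - 1 - 2d > d \:.
\eeq
Constants may depend on~$n$. For a large parameter~$K$ we introduce two lengths, an increasing sequence of times and an exponent by
\[ \ell = K^{-\alpha} \:, \quad r = K^{1/n} \:, \quad s_k = K^{-1+\frac{k}{4n+2}} \;\; (0 \leq k \leq 2n+1) \:, \quad m = (n+1)(4n+2) \:. \]
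The symbol~$O(K^{-\infty})$ denotes a quantity which is~$O(K^{-l})$ for all~$l$. For operators, such symbols refer to the operator norm.

In this section the particles are distinguishable. For a finite set~$I$ of particles and a graph~$\gamma$ with vertex set~$I$, let~$H_I(\gamma)$ be the Hamiltonian in which only the pairs~$e \in \gamma$ interact. It is bounded below in terms of~$|I|$. The operators~$e^{-sH_I(\gamma)}$ and~$H_I(\gamma)\, e^{-sH_I(\gamma)}$ are extended by zero to all of~$L^2(D^I)$. The semigroup is the tensor product of those of the components of~$\gamma$.

A \emph{family} on~$I$ assigns to each graph~$\gamma$ a bounded operator~$Y(\gamma)$ on~$L^2(D^I)$. Families on subsets of~$I$ are regarded as families on~$I$ by restricting the graph. The differences and the connected part of a family are
\[ \partial_\gamma Y = \sum_{\gamma' \subset \gamma} (-1)^{|\gamma \setminus \gamma'|}\, Y(\gamma') \:, \qquad
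Y^{\rm{c}}(\gamma) = \sum_{\gamma' \subset \gamma \text{ connected on } I} \partial_{\gamma'} Y \:. \]
M\"obius inversion gives~$Y(\gamma) = \sum_{\gamma' \subset \gamma} \partial_{\gamma'} Y$, and consequently
\beq \label{leibniz}
\partial_\gamma (Y Y') = \sum_{\gamma_1 \cup \gamma_2 = \gamma} (\partial_{\gamma_1} Y) (\partial_{\gamma_2} Y') \:.
\eeq
Note that~$Y^{\rm{c}}$ vanishes on disconnected graphs, whereas~$(Y-Y^{\rm{c}})(\gamma)$ is a linear combination of values of~$Y$ on disconnected graphs.

Given a constant~$c$, we set
\[ w(x) = \begin{cases} 1 & \text{if~$|x| \leq r_0 + c \ell$} \\ \ell & \text{if~$r_0 + c\ell < |x| \leq c r$} \\ 0 & \text{otherwise} \end{cases}
\qquad \text{and} \qquad w_\gamma = \prod_{\{i,j\} \in \gamma} w(x_i-x_j) \:. \]
Since~$r^d \leq 1/\ell$ by~\eqref{bdef}, this weight is small outside the core,
\beq \label{wsmall}
\int_{|x| \geq r_0 - 2\ell} w(x)^2\, dx \leq C \ell \:.
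\eeq
A family depending on~$K$ and~$D$ is called \emph{regular} if, for some~$c$ independent of~$K$ and~$D$, every~$Y(\gamma)$ enlarges supports by at most~$c\ell$ in each variable and
\beq \label{regular}
\| (\partial_\gamma Y)\, \psi \| \leq c\, \| w_\gamma\, \psi \| \qquad \text{for all~$\gamma$ and~$\psi$} \:.
\eeq
The value of~$c$ will be increased finitely many times.

Our basic family~$T_I(s)$ is obtained from the Feynman-Kac formula for~$e^{-sH_I(\gamma)}$ by keeping only paths of diameter at most~$\ell$ and by setting~$V(x)=0$ for~$|x|>r$. By time reversal, its values are self-adjoint.

\begin{Lemma} \label{lemmaregular}
Sums, products and connected parts of regular families are regular. For~$0<s \leq K^{-1/2}$, the family~$T_I(s)$ is regular, and~$T_I(s) = e^{-sH_I} + O(K^{-\infty})$.
\end{Lemma}
\begin{proof}
Sums and connected parts are obvious. For products we use~\eqref{leibniz}. Let~$w'$ be the weight with constant~$3c$, and decompose~$\psi$ according to the finitely many values of~$w'_{\gamma_1}$. After applying~$\partial_{\gamma_2} Y'$ to one of the pieces, $w_{\gamma_1}$ is bounded on the support by the corresponding value. Thus each term in~\eqref{leibniz}, applied to~$\psi$, is bounded by~$C\, \|w'_{\gamma_1} w_{\gamma_2} \psi\| \leq C\, \|w'_\gamma \psi\|$.

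The Feynman-Kac weight of~$\partial_\gamma T_I(s)$ is~$\prod_{e \in \gamma} (e^{-\int V(q_e)}-1)$, with the truncated potential. Each factor is bounded, and it vanishes if~$|q_e(s)| > r+2\ell$. If~$|q_e(s)| > r_0+3\ell$, it is bounded by~$C s \ell^{-p} \leq C \ell$. This proves~\eqref{regular}. Finally, the discarded paths have probability at most~$C e^{-\ell^2/(Cs)}$, and the discarded part of~$V$ is uniformly~$O(K^{-\infty})$. The Schur test gives the last claim.
\end{proof}

We say that a family~$Y$ on~$I$ \emph{vanishes at level}~$k$ if
\[ Y(\gamma)\, e^{-s_k H_I(\gamma)} = O(K^{-n}) \qquad \text{for all~$\gamma$} \:. \]
It then vanishes at all higher levels. By the spectral theorem and the choice of~$m$,
\beq \label{highlow}
\big(1-T_I(s_k) \big)^m\, e^{-s_{k+1} H_I} = O \big( (s_k/s_{k+1})^m \big) = O(K^{-n-1}) \:.
\eeq

A \emph{system}~$Y=(Y_I)$ consists of self-adjoint families for all~$I$ with~$1 \leq |I| \leq n$, compatible with relabeling, such that~$K^{-1} Y_I$ is regular. It is \emph{connected} if~$Y_I=Y_I^{\rm{c}}$. We write~$(\Sigma Y)_I = \sum_{\emptyset \neq J \subset I} Y_J$. For~$j \in \{0,n\}$, we define a linear map~$\Ren_j$ from systems to connected systems by recursion in~$|I|$:
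\beq \label{recursion}
\begin{split}
X_I &= Y_I - \sum_{\emptyset \neq J \subsetneq I} (\Ren_j Y)_J \:, \qquad E_I = \big(1-T_I(s_{j+|I|}) \big)^m \:, \\
(\Ren_j Y)_I &= \big( X_I - E_I X_I E_I \big)^{\rm{c}} \:.
\end{split}
\eeq
Thus we subtract what is already represented by fewer particles, and we discard the block which maps high energies to high energies.

\begin{Lemma} \label{lemmarec}
Let~$Y$ be a system.
\begin{itemize}[leftmargin=2em]
\item[{\rm{(a)}}] Suppose that for every graph~$\gamma$ on~$I$, with components~$I_1, I_2, \ldots$,
\[ \Big( Y_I - \sum\nolimits_i Y_{I_i} \Big)(\gamma)\; e^{-s_{j+1} H_I(\gamma)} = O(K^{-n}) \:. \]
Then~$Y_I - (\Sigma \Ren_j Y)_I$ vanishes at level~$j+|I|+1$.
\item[{\rm{(b)}}] If all~$Y_I$ vanish at level~$j+1$, then~$\Ren_j Y = O(K^{-n})$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let~$k=j+|I|$ and~$F_I = 1-E_I$. Up to~$O(K^{-\infty})$, the operator~$F_I$ equals~$e^{-s_k H_I}$ times a bounded operator. Since~$X-EXE = XF+FX-FXF$ and all factors are self-adjoint, for each graph we have the implication
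\beq \label{imply}
X_I\, e^{-s_k H_I} = O(K^{-n}) \quad \Longrightarrow \quad X_I - E_I X_I E_I = O(K^{-n}) \:.
\eeq
Part~(b) follows by induction in~$|I|$.

For~(a) we again use induction. If~$\gamma$ is disconnected, only sets~$J$ within one component contribute to~$X_I(\gamma)$, so that
\[ X_I = \Big( Y_I - \sum\nolimits_i Y_{I_i} \Big) + \sum\nolimits_i \big( Y - \Sigma \Ren_j Y \big)_{I_i} \:. \]
The semigroup factorizes, and~$j+|I_i|+1 \leq k$. Hence~\eqref{imply} applies to every disconnected graph. Therefore, taking the connected part in~\eqref{recursion} changes the value on any graph only by~$O(K^{-n})$. We conclude that
\[ Y_I - (\Sigma \Ren_j Y)_I = E_I X_I E_I + O(K^{-n}) \:. \]
Since~$X_I = O(K)$, the claim follows from~\eqref{highlow}.
\end{proof}

We apply this to a truncated logarithm of the semigroup,
\beq \label{Gdef}
H^K_I = K \sum_{l=1}^m \frac{1}{l} \big(1-T_I(s_0) \big)^l \:, \qquad G^K = \Ren_0 H^K \:.
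\eeq
For~$x \geq -1$ one has~$|x - \sum_{l \leq m} (1-e^{-x})^l/l| \leq C |x|^{m+1}$. Hence~$H_I - H_I^K$ vanishes at level one. As~$H_I$ is additive over components, Lemma~\ref{lemmarec}~(a) shows that
\beq \label{Gapprox}
H_I - (\Sigma G^K)_I \quad \text{vanishes at level~$n+1$} \qquad \text{if~$|I| \leq n$} \:.
\eeq

To obtain estimates which are uniform in the container, we shall let~$K$ increase with the distance from the origin. For this purpose we must split~$G^{2K}-G^K$ into local pieces, each of which vanishes at low energies.

If~$Y$ is a connected system, \eqref{regular} implies that
\beq \label{tree}
\| Y_J(\gamma)\, \psi \| \leq C K \sum_{\text{trees } \mathsf{T} \text{ on } J} \| w_{\mathsf{T}}\, \psi \| \:.
\eeq
For~$z \in \Z^d$, let~$\chi$ be the indicator function of the event that the center of mass of~$J$ lies in~$z+[0,1)^d$, and set~$(Y_z)_J = \frac{1}{2} (\chi Y_J + Y_J \chi)$. Then~$Y = \sum_z Y_z$, where the range of this sum is finite and depends only on~$D$. By~\eqref{tree}, the connected system~$Y_z$ is \emph{supported} in the cube~$Q_z = z + \Lambda_{cr}$, meaning that~$(Y_z)_J$ vanishes on the orthogonal complement of~$L^2(Q_z^J)$.

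\begin{Prp} \label{prpW}
There are connected systems~$W^K_z$ supported in~$Q_z$ such that~$G^{2K} - G^K = \sum_z W^K_z$ and all~$(\Sigma W^K_z)_I$ vanish at level~$2n+1$. All constants are uniform in~$z$.
\end{Prp}
\begin{proof}
Let~$M = G^{2K}-G^K$. By~\eqref{Gapprox}, $\Sigma M$ vanishes at level~$n+1$. Hence~$\Theta := \Ren_n \Sigma M = O(K^{-n})$ by Lemma~\ref{lemmarec}~(b). We set
\[ W^K_z = M_z - \Ren_n \Sigma M_z + \Theta_z \:. \]
These systems add up to~$M$ by linearity. Since~$\Sigma M_z$ is exactly additive over components, Lemma~\ref{lemmarec}~(a) gives the vanishing at level~$2n+1$. Every term in the recursion for~$\Ren_n \Sigma M_z$ contains a factor~$(M_z)_J$. By finite propagation, it vanishes unless some particle is within distance~$Cr$ of~$z$. In view of~\eqref{tree}, this gives the support property.
\end{proof}

\section{A Local Effective Hamiltonian} \label{seceff}
A connected system~$Y$ defines an operator~$\mathbf{Y} = \sum_{1 \leq |J| \leq n} Y_J$ on~$\F(D)$, where~$J$ runs over sets of particles. Here and below, a family without argument is evaluated on the complete graph. The operator~$\mathbf{Y}$ is bounded and symmetric in each sector, and thus self-adjoint. If~$Y$ is supported in~$Q$, then~$\mathbf{Y}$ acts only on the particles in~$Q$, commutes with~$N(Q)$ and satisfies
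\beq \label{crude}
\| \mathbf{Y} \psi \| \leq C K\, \| N(Q)^n \psi \| \:.
\eeq
The following estimate is the central step.

\begin{Prp} \label{prpmain}
Uniformly in~$z$ and~$D$, one has~$\| \bW^K_z \rho^{1/2} \|_2 \leq C K^{-b}$.
\end{Prp}
\begin{proof}
We omit the indices~$K$ and~$z$. Let~$s = s_{2n+1} = K^{-1/2} < \beta/4$ and
\[ \xi = Z^{-s/\beta} \rho^{1/2-s/\beta} \:, \qquad \zeta = \bW \rho^{1/2} = \sum\nolimits_J W_J\, e^{-sH} \xi \:. \]
For each~$J$ we expand~$e^{-sH}$ until either the cluster containing~$J$ decouples from the other particles, or it has~$n+1$ members.

\emph{Step 1: Expansion of the weight.} For~$0 \leq \lambda < 1$, let~$V_\lambda = \lambda V/(1+(1-\lambda) V_+)$, read as~$\lambda/(1-\lambda)$ where~$V=\infty$, and let~$V_1=V$. We fix the paths and set
\[ B_e(\lambda) = e^{-\int_0^s V_\lambda(q_e)} \:, \qquad f_e = \min \Big( 1, \int_0^s |V(q_e)| \Big) \:. \]
The positive and negative parts of~$V_\lambda$ increase with~$\lambda$. Therefore~$B_e$ is uniformly bounded, continuous on~$[0,1]$ and continuously differentiable on~$[0,1)$, with~$B_e(0)=1$ and total variation at most~$C f_e$.

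Start with~$I=J$ and the weight~$\prod_e B_e(\lambda_e)$, where all~$\lambda_e=1$. Multiply the parameters of all pairs joining~$I$ to its complement by a new variable~$t$. Write the value at~$t=1$ as the value at~$t=0$ plus the integral of the derivative. Each term of the derivative selects a pair~$\{i,j\}$ with~$i \in I$ and~$j \notin I$. In this term, add~$j$ to~$I$ and repeat, stopping when~$|I|=n+1$. At each stage, the parameter of a pair~$\{i,j\}$ with~$i \in I$, $j \notin I$ is a number~$\lambda_i$ independent of~$j$. The pairs outside~$I$ keep the parameter one. We obtain
\beq \label{expand}
\prod_e B_e(1) = \sum_{\substack{I \supset J \\ |I| \leq n+1}} \;\prod_{e \cap I = \emptyset} B_e(1) \int \prod_{i \in I,\, j \notin I} B_{\{i,j\}}(\lambda_i) \; d\mathfrak{m}_{J,I}(\lambda) \:,
\eeq
with signed measures~$\mathfrak{m}_{J,I}$ on~$[0,1]^I$ which depend only on the paths in~$I$. Integrating over the interpolation variables in reverse order, one finds that their total variation satisfies
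\beq \label{forest}
\| \mathfrak{m}_{J,I} \| \leq C \sum_{\mathsf{F}} \prod_{e \in \mathsf{F}} f_e \:.
\eeq
Here~$\mathsf{F}$ runs over the forests on~$I$ in which each tree has exactly one vertex in~$J$.

If~$|I| \leq n$, the measure~$\mathfrak{m}_{J,I}$ is a point mass at~$\lambda=0$. Its mass is
\beq \label{mayer}
\sum\nolimits_\gamma \prod\nolimits_{e \in \gamma} \big( B_e(1)-1 \big) \:,
\eeq
summed over the graphs on~$I$ all of whose components meet~$J$. Indeed, \eqref{expand} for at most~$n$ particles determines the masses recursively, and by the Mayer expansion, \eqref{mayer} satisfies the same recursion.

\emph{Step 2: The operator identity.} We insert~\eqref{expand} into~\eqref{FK}. By permutation symmetry, we may take~$I = \{1, \ldots, k\}$. Integrating over the remaining paths gives
\beq \label{sumk}
\|\zeta\|_2^2 = \sum_{k=1}^{n+1} \frac{1}{k!} \Big\la a_k \zeta, \sum_{J \subset I,\; 1 \leq |J| \leq n} W_J\, S_{J,k}\, a_k \xi \Big\ra \:,
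\eeq
with the inner product of Hilbert-Schmidt valued functions on~$D^k$, and
\[ (S_{J,k} \Psi)(x) = \E_x \Big[ \int \T_v(s)\, \Psi(q(s)) \; d\mathfrak{m}_{J,I}(\lambda) \Big] \:, \qquad v(u, \cdot) = \sum_{i \in I} V_{\lambda_i}(q_i(u) - \cdot) \:. \]
Let~$k \leq n$. Since~$W_J$ is connected, \eqref{leibniz} and~\eqref{mayer} show that
\[ \sum\nolimits_J W_J\, S_{J,k} = U_k \otimes e^{-sH} \qquad \text{with} \qquad U_k = \big( (\Sigma W)_I\; e^{-sH_I} \big)^{\rm{c}} \:. \]
Proposition~\ref{prpW} therefore gives
\beq \label{closed}
\| U_k \| \leq C K^{-n} \:.
\eeq

\emph{Step 3: A pointwise bound.} By Lemma~\ref{lemmaschatten} and H\"older's inequality, with~$\frac{1}{2} = \frac{s}{\beta} + \frac{1}{4} + (\frac{1}{4} - \frac{s}{\beta})$,
\beq \label{holder}
\| \T_v(s)\, a_k(y)\, \xi \|_2 \leq C \:.
\eeq
The left side vanishes if~$y$ is inadmissible. Note that the powers of~$Z$ have cancelled, and that the argument holds for both statistics.

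Let~$\chi(x)$ be the indicator function of the event that all distances in~$x \in D^k$ are at least~$r_0-2\ell$, and let~$\delta(x) = \max_{i \in I} \min_{j \in J} |x_i-x_j|$. We claim that for every~$l$,
\beq \label{pointwise}
\| (S_{J,k}\, a_k \xi)(x) \|_2 \leq C\, \chi(x) \sum\nolimits_{\mathsf{F}} w_{\mathsf{F}}(x) + C_l\, K^{-l} \big(1+\delta(x) \big)^{-l} \:.
\eeq
By~\eqref{forest} and~\eqref{holder}, we must estimate the expectation of~$\prod_{e \in \mathsf{F}} f_e$ over the paths with admissible endpoint. Suppose that all~$k$ paths have diameter at most~$\ell$ and all edges of~$\mathsf{F}$ have length at most~$r$. Then~$\chi(x)=1$, and~$f_e \leq C w(x_e)$ as in Lemma~\ref{lemmaregular}. This gives the first term. The event that some path has larger diameter has probability~$O(K^{-\infty})$. Moreover, $\E_x[f_e^2] \leq C_l (1+|x_e|)^{-l}$ by~(iii), and if~$\delta(x)>0$, the longest edge has length at least~$\delta(x)/n$. Hence the Schwarz inequality bounds all other contributions by the second term.

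\emph{Step 4: Conclusion.} Choose a cube~$Q' \supset Q_z$ with center~$z$ and side~$Cr$ such that~$w_{\mathsf{F}}(x)=0$ whenever~$x_J \in Q_z^J$ and~$x \notin (Q')^k$. Let~$X$ be a product of~$k$ sets, each being~$Q'$ or a unit cube. By~\eqref{crude} and Proposition~\ref{prpmoments},
\[ \| 1_X\, a_k \zeta \| \leq C K\, r^{d(n+k/2)} \leq C K^{1+2d} \:. \]
Outside~$(Q')^k$, only the second term of~\eqref{pointwise} contributes to~\eqref{sumk}. Summing over unit cubes in the variables outside~$J$, this contribution is~$O(K^{-\infty})$.

Now consider~$x \in (Q')^k$. If~$k \leq n$, we restrict~$a_k \xi$ to the configurations in the cube twice as large as~$Q'$. The error is~$O(K^{-\infty})$, because it comes from paths of diameter at least one. By~\eqref{closed} and~\eqref{holder}, the second argument of the inner product in~\eqref{sumk} then has norm at most~$C K^{-n} r^{dk/2} \leq C K^{-n+d/2}$.

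If~$k=n+1$, we combine~\eqref{tree} and~\eqref{pointwise}. The union of~$\mathsf{T}$ and~$\mathsf{F}$ is a tree with~$n$ edges. Integrating along this tree with~\eqref{wsmall} bounds the same norm by~$C K r^{d/2} \ell^{n/2}$. Altogether,
\[ \|\zeta\|_2^2 \leq C K^{2+3d-\alpha n/2} \leq C K^{-2b} \:. \qedhere \]
\end{proof}

\begin{Corollary} \label{corsum}
With~$K_j = 2^j K$, one has in the Hilbert-Schmidt norm
\beq \label{telescope}
H \rho^{1/2} = \bG^K \rho^{1/2} + \sum_{j=0}^\infty \sum_z \bW_z^{K_j} \rho^{1/2} \:.
\eeq
\end{Corollary}
\begin{proof}
For a fixed container the series converges by Proposition~\ref{prpmain}, and the partial sums are~$\bG^{K_j} \rho^{1/2}$. It remains to show that~$\bG^K \psi \rightarrow H \psi$ as~$K \rightarrow \infty$ for each eigenfunction~$\psi$ with a fixed particle number~$N$. Here constants may depend on~$\psi$ and~$D$. For~$I=\{1, \ldots, N\}$, with~$H^K_I$ as in~\eqref{Gdef}, consider the family
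\[ Y = \Big( H^K_I - \sum\nolimits_{|J| \leq n} G^K_J \Big)\, T_I(s_{n+1}) \:. \]
If all components of~$\gamma$ have at most~$n$ vertices, \eqref{Gapprox} gives~$Y(\gamma) = O(K^{-n})$. The same holds for the subgraphs of~$\gamma$, and hence for~$\partial_\gamma Y$. Any other graph contains a tree with~$n$ edges. The function~$\psi$ is bounded by~\eqref{FK}, and it vanishes on inadmissible configurations. Since~$K^{-1} Y$ is regular, \eqref{wsmall} gives~$\|(\partial_\gamma Y) \psi\| \leq C K \ell^{n/2}$ for these graphs. Thus~$Y \psi \rightarrow 0$. As~$H_I - H_I^K$ vanishes at level one, it follows that~$(H - \bG^K)\, e^{-s_{n+1} H} \psi \rightarrow 0$, which is the claim.
\end{proof}

We now assemble the effective Hamiltonian. Let~$R \geq K$, and let~$|z|$ denote the maximum norm. The operators
\[ g_z = \bG^K_z \; 1 \big( N(Q_z) \leq r^{d+1} \big) \]
are self-adjoint, and~$\|g_z\| \leq C K^{d+2}$ by~\eqref{crude}. All moments of~$N(Q_z)/r^d$ are bounded, so that~$\|(\bG^K_z - g_z) \rho^{1/2}\|_2 = O(K^{-\infty})$. We set
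\[ \hat{H} = \sum_{|z| \leq R} g_z + H_{\rm{out}} \:, \qquad
H_{\rm{out}} = \sum_{|z|>R} \bG^K_z + \sum_{j<j_1} \; \sum_{|z| > R+K_j} \bW^{K_j}_z \:. \]
Here~$j_1$ is chosen, depending on~$D$, such that the terms with~$j \geq j_1$ in~\eqref{telescope} have total norm at most~$K^{-b}$. Both operators are bounded in each sector and self-adjoint. For large~$K$, the operator~$H_{\rm{out}}$ acts only on the particles outside~$\Lambda_{3R/4}$. Since~$b>d$, Proposition~\ref{prpmain} and Corollary~\ref{corsum} give
\beq \label{Heff}
\| (H - \hat{H}) \rho^{1/2} \|_2 \leq C \sum_{j \geq 0} (R+K_j)^d\, K_j^{-b} \leq C R^d K^{-b} \:,
\eeq
uniformly in the container.

\section{Existence of the Time Evolution} \label{secproof}
We first prove Theorem~\ref{thmmain}~(a). Let~$K = R^{\varepsilon/(2d+4)}$, and choose~$n$ so large that~$R^d K^{-b} \leq R^{-2}$. Assume that~$\|A\| \leq 1$, $D \supset \Lambda_R$ and~$|t| \leq R^{1-\varepsilon}$. We set
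\[ H_{\rm{in}} = \sum_{|z| \leq R/2} g_z \:, \qquad A'(t) = e^{itH_{\rm{in}}} A\, e^{-itH_{\rm{in}}} \;\in\; \B(\Lambda_{3R/4}) \:. \]
The truncated paths which define~$H_{\rm{in}}$ do not reach~$\partial D$. Hence~$A'(t)$ is independent of~$D$, and it does not involve~$\beta$.

Since~$H_{\rm{out}}$ commutes with~$\B(\Lambda_{3R/4})$, Duhamel's formula gives
\beq \label{duhamel}
\big\| e^{it\hat{H}} A\, e^{-it\hat{H}} - A'(t) \big\| \leq |t| \sup_{|u| \leq |t|} \;\sum_{R/2 < |z| \leq R} \big\| [g_z, A'(u)] \big\| \:.
\eeq
We use the Lieb-Robinson bound in the following form (see~\cite{LR}, and~\cite{NSY} for fermions). Suppose that a Hamiltonian is a finite sum of even local terms of norm at most~$g$, and that each of their supports, as well as that of~$A$, meets at most~$h$ of these supports. Let~$B$ be even, and suppose that it takes at least~$l$ overlapping supports to join~$A$ to~$B$. Then
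\[ \| [B, A(u)] \| \leq 2\, \|A\|\, \|B\|\, \frac{(2 g h |u|)^l}{l!} \:. \]
In our case~$g \leq C K^{d+2}$, $h \leq C r^d$ and~$l \geq R/(Cr)$. Thus~$g h |t|/l \leq C K^{2d+3} R^{-\varepsilon} = C/K$, and~\eqref{duhamel} decays faster than any power of~$R$.

Next let~$X(t) = e^{itH} - e^{it\hat{H}}$, regarded as a map from~$P\F(D)$ to~$\F(D)$. As~$\rho$ commutes with~$H$, Duhamel's formula and~\eqref{Heff} yield~$\|X(\pm t)\, \rho^{1/2}\|_2 \leq C/R$. Moreover,
\[ \big( \tau^D_t(A) - e^{it\hat{H}} A\, e^{-it\hat{H}} \big) \rho^{1/2} = X(t)\, A \rho^{1/2} e^{-itH} + e^{it\hat{H}} A\, X(-t)\, \rho^{1/2} \:. \]
By Proposition~\ref{prpdom}, the right side tends to zero in the Hilbert-Schmidt norm, uniformly in~$t$ and~$D$. This proves~\eqref{cone} with~$A'(t)$ in place of~$A_R(t)$.

To restore the hard core, we write~$P = P' P''$, where~$P'$ imposes the constraint on the pairs with a member in~$\Lambda_{3R/4}$ and~$P''$ on all other pairs. Since~$P''$ commutes with~$A'(t)$, the operator~$A_R(t) := P' A'(t) P'$ lies in~$\A(\Lambda_R)$, and~$A_R(t) \rho^{1/2} = P A'(t) \rho^{1/2}$. This proves part~(a).

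We turn to part~(b). Convergent subsequences exist by Proposition~\ref{prpmoments} and a diagonal argument. Fix~$\varepsilon=1/2$. Combining~\eqref{cone} with Proposition~\ref{prpdom}, we obtain for all~$A, B \in \A$
\beq \label{strong}
\lim_{R \rightarrow \infty}\; \sup_{D \supset \Lambda_R} \big\| \big( \tau^D_t(A) - A_R(t) \big) B \rho_D^{1/2} \big\|_2 = 0 \:,
\eeq
locally uniformly in~$t$. Hence the uniformly bounded operators~$\pi(A_R(t))$ converge strongly to operators~$A(t) \in \M$. These are strongly continuous in~$t$, and they satisfy~$A(0) = \pi(A)$ and~$A(t)^* = A^*(t)$. Applying~\eqref{strong} to one factor at a time, from right to left, we see that the left side of~\eqref{green} exists and equals~$\la \Omega, A_1(t_1) \cdots A_k(t_k) \Omega \ra$.

This expression is invariant under a common shift of all times, because the same is true in every container. Therefore
\[ U(t)\; A_1(t_1) \cdots A_k(t_k)\, \Omega := A_1(t_1+t) \cdots A_k(t_k+t)\, \Omega \]
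defines a strongly continuous unitary group~$U(t) = e^{itL}$ on~$\Hil$ which fixes~$\Omega$. It satisfies~$U(t)\, \pi(A)\, U(-t) = A(t) \in \M$ for all~$t \in \R$. This gives~$\tau_t(\M) = \M$ as well as~\eqref{green}.

Finally, the functions~$t \mapsto \omega_{D_\nu}(A\, \tau^{D_\nu}_t(B))$ extend analytically to the strip~$0 < \operatorname{Im} t < \beta$. They are bounded there by~$\|A\|\, \|B\|$ and take the values~$\omega_{D_\nu}(\tau^{D_\nu}_t(B) A)$ at~$t+i\beta$. By~\eqref{green}, the boundary values converge pointwise to continuous functions. The Poisson formula for the strip thus gives the KMS condition for~$\pi(A)$ and~$\pi(B)$. It extends to~$\M$ by Kaplansky's theorem, because the boundary values depend continuously, uniformly in~$t$, on the vectors obtained by applying the two operators and their adjoints to~$\Omega$. Theorem~\ref{thmmain} is proved. \qed

\end{document}
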